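\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\slope}{\operatorname{sl}}

\title[Milnor's conjecture with a weight]{\bf Milnor's conjecture for 3-manifolds with nonnegative Bakry-Emery Ricci tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a complete 3-manifold with nonnegative Bakry-Emery Ricci curvature has a finitely generated, virtually abelian fundamental group. No assumption is made on the weight $f$. In the orientable case, the groups that occur are exactly those that occur under nonnegative sectional curvature. We also show that the Whitehead manifold carries no such structure.
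\end{abstract}
\maketitle

\section{\bf{Introduction}}

Let $(M,g)$ be a complete connected Riemannian manifold and let $f$ be a smooth function on $M$. The natural Laplacian for the measure $e^{-f}dv$ is $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$, and the natural curvature is the Bakry-Emery Ricci tensor \cite{BE}
$$Ric_f=Ric+\nabla^2f.$$
When $f$ is bounded, the condition $Ric_f\geq0$ behaves much like $Ric\geq0$. The splitting theorem holds \cite{Lc}, and so does volume comparison \cite{WW}. Both fail for general $f$, and much less is known about the topology of $M$.

Milnor \cite{Mi} conjectured that a complete manifold with $Ric\geq0$ has a finitely generated fundamental group. In dimension three this was proved with stable minimal surfaces, by Schoen and Yau \cite{SY} for $Ric>0$ and by G. Liu \cite{L1} in general. Other proofs are due to Pan \cite{Pa} and to Cucinotta, Magnabosco and Semola \cite{CMS}. Bru\`e, Naber and Semola \cite{BNS1}\cite{BNS2} found counterexamples in dimensions at least six, and Wu and Yan \cite{WY} have recently done so in dimensions four and five.

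In \cite{L2}, Liu asked what can be said about a 3-manifold with $Ric_f\geq0$. He showed that if $M$ is noncompact, $f$ is bounded and $Ric_f$ has rank at least two everywhere, then $M$ is contractible or its universal cover splits. Fujitani and Sakurai \cite{FS} extended his argument to the 1-weighted Ricci curvature, and Carron \cite{Ca} treated certain weights arising from spectral Ricci bounds. The bound on $f$ is used in \cite{L2} to give weighted minimizing surfaces quadratic area growth, and without it the stability inequality yields no rigidity. You and Zhang \cite{YZ} have classified open 3-manifolds of nonnegative scalar curvature, but $Ric_f\geq0$ gives no sign to the scalar curvature.

In this paper we determine the fundamental group for arbitrary $f$. It is finitely generated and virtually abelian. If $M$ is noncompact and orientable, it is finite, $\Z$, $\Z^2$ or the Klein bottle group (Theorem 2). In particular, Milnor's conjecture holds for weighted 3-manifolds satisfying $CD(0,N)$, for every $N\in[3,\infty]$.

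The main task is to exclude noncyclic subgroups of $\Q$. We remove a homotopically nontrivial knot $K$ from $M$ and study its complement in two ways. The heat kernel produces long chains of commuting elements in $\pi_1(M\setminus K)$, and these force $K$ to be a cable many times over. The Bochner formula, twisted by a line bundle with small flux through $K$, bounds the amount of cabling. Neither step uses volume comparison or minimal surfaces. Twisting by almost flat bundles goes back to Gromov and Lawson \cite{GL}. Knot complements and flat twists are also used, for the Dirac operator, in \cite{YZ}.

The paper is arranged as follows. Section 2 contains the Bochner inequality, and section 3 applies it to the Whitehead manifold. The example in section 4 shows that the alternative of \cite{L2} fails for unbounded $f$, even on aspherical manifolds. Section 5 collects facts on 3-manifold groups. Subgroups of $\Q$ are excluded in section 6, and the main theorem is proved in section 7.

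\section{\bf{A twisted Bochner inequality}}

All integrals and $L^2$ norms are taken with respect to $e^{-f}dv$. For a smooth real 1-form $A$, let $d_A=d+iA\wedge$ and $\nabla^A=\nabla+iA\otimes$ act on complex forms, and let $d_A^*$ be the formal adjoint of $d_A$.

\begin{prop}
Let $(M^3,g,e^{-f}dv)$ be complete, with $Ric_f\geq0$ and $dA=0$ outside a compact set. If $\xi$ is a smooth 1-form with $\xi,d_A\xi\in L^2$ and $d_A^*\xi=0$, then
$$\int|\nabla^A\xi|^2+Ric_f(\xi,\bar\xi)\leq\int|d_A\xi|^2+|dA||\xi|^2.$$
\end{prop}
\begin{proof}
For compactly supported $\eta$, the weighted Weitzenb\"ock formula reads
$$\int|d_A\eta|^2+|d_A^*\eta|^2=\int|\nabla^A\eta|^2+Ric_f(\eta,\bar\eta)+\langle\mathcal F\eta,\eta\rangle,$$
where $\mathcal F$ is contraction with the curvature $i\,dA$. Take $\eta=\varphi\xi$, where $\varphi$ is a cut-off function equal to $1$ on a ball of radius $R$, with $|\nabla\varphi|\leq2/R$. Let $R\to\infty$ and use Fatou's lemma.
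\end{proof}

The case $A=0$ has the following well known consequence.

\begin{cor}
Let $\mathcal H$ be the image of $H^1_c(M;\R)\to H^1(M;\R)$. If $Ric_f\geq0$ outside a compact set, then $\dim\mathcal H<\infty$. If $Ric_f\geq0$ everywhere and $\mathcal H\neq0$, then $M$ has a nonzero parallel 1-form.
\end{cor}
\begin{proof}
Project a closed compactly supported form onto the orthogonal complement of $dC_c^\infty$. This does not change its periods. So every class in $\mathcal H$ contains a smooth form $\xi\in L^2$ with $d\xi=d^*\xi=0$. By Proposition 1, all such forms satisfy $\|\nabla\xi\|\leq C\|\xi\|_{L^2(\Omega)}$ for a fixed compact domain $\Omega$, and we can take $C=0$ if $Ric_f\geq0$. Restriction to $\Omega$ is therefore injective on these forms, and its image is finite dimensional by Rellich's theorem.
\end{proof}

\section{\bf{An application to the Whitehead manifold}}

The theorem of \cite{L2} does not distinguish between contractible manifolds. The simplest use of a knot complement rules out the classical exotic one.

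\begin{theorem}
The Whitehead manifold admits no complete metric $g$ and function $f$ with $Ric_f\geq0$ outside a compact set.
\end{theorem}
\begin{proof}
The Whitehead manifold $M$ is a union of solid tori $V_0\subset V_1\subset\cdots$, where each $V_{j+1}\setminus\operatorname{int}V_j$ is a copy of the Whitehead link exterior $W$. The hyperbolic structure of $W$ gives a representation $\pi_1W\to PSL_2(\Z[i])$. One cusp group consists of the upper unipotent matrices with entry in $\Z+2i\Z$. The other consists of the lower unipotent matrices with entry in $(i-1)(\Z+2i\Z)$. Modulo $3$, they map onto two different subgroups isomorphic to $(\Z/3)^2$.

Hence $W$ has a connected regular cover, of degree $9q$ with $q\geq2$, in which each boundary torus $T$ has $q$ preimages, each corresponding to $3\pi_1T$. This subgroup is characteristic. So, as in \cite{He}, copies of the cover can be glued to a finite cover of $M\setminus\operatorname{int}V_0$. Fill its boundary with solid tori, and extend the lifts of $g$ and $f$ over them. The result is complete, and $Ric_f\geq0$ outside a compact set.

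Choose one torus over each $\partial V_j$, $j\geq1$. Since $q\geq2$, the complement of their union is connected. Their Thom forms are therefore linearly independent in $\mathcal H$, contrary to Corollary 1.
\end{proof}

\section{\bf{An example}}

On $\R^3$ let $g=dt^2+e^{2h(t)}(dx^2+dy^2)$ and $f=2h(t)+\psi(t)$. Then $Ric_f$ is diagonal. For a unit vector $e\perp\partial_t$,
$$Ric_f(e,e)=-h''+\psi'h',\qquad Ric_f(\partial_t,\partial_t)=\psi''-2h'^2.$$
Take $h=-\frac12\arctan t$ and $\psi'=\arctan t-3$. The two expressions become
$$\frac{1}{2(1+t^2)}\Big(3-\arctan t-\frac{2t}{1+t^2}\Big),\qquad\frac1{1+t^2}-\frac1{2(1+t^2)^2},$$
and both are positive.

Dividing by translations, we get complete metrics with $Ric_f>0$ and bounded $|\nabla f|$ on $\mathbb S^1\times\R^2$ and $\mathbb T^2\times\R$. For bounded $f$ this is impossible by \cite{L2}. The planes $x=\mathrm{const}$ form a foliation by $f$-minimal surfaces, so they minimize weighted area, although $Ric_f(n,n)>0$ along them.

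\section{\bf{Subgroups of 3-manifold groups}}

In this section $W$ is a connected orientable 3-manifold without boundary. We say that $W$ has a \emph{closed summand} if $W=Q\#W'$ with $Q$ closed and $\pi_1Q\neq1$. We call a group \emph{small} if it is trivial, $\Z$, $\Z^2$ or the Klein bottle group. In a small group any two squares commute. We use the following results.

\begin{itemize}
\item[(a)] A finitely generated subgroup of $\pi_1W$ is the group of a compact 3-manifold \cite{Sc}. If it is virtually solvable and has cohomological dimension at most $2$, it is small \cite{EM}\cite{AFW}.
\item[(b)] An abelian subgroup of $\pi_1W$ which is not finitely generated embeds in $\Q$ \cite{EM}.
\item[(c)] A compact orientable irreducible 3-manifold with nonempty incompressible boundary contains finitely many disjoint $\pi_1$-injective Seifert submanifolds with the following property. If $a\neq1$ has nonabelian centralizer, this centralizer is conjugate into the group of one of them, and $a$ becomes a power of the fiber \cite[II.4, VI.1]{JS}.
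\item[(d)] Suppose a closed orientable irreducible 3-manifold is not finitely covered by a torus bundle. Then no nontrivial element of its group fixes a segment of length greater than $4$ in the JSJ tree \cite{WZ}.
\item[(e)] If a finite subset of $GL_3(\mathbb C)$ generates a group which is not virtually solvable, then two words of universally bounded length in it generate a free group of rank two \cite{Br}.
\item[(f)] In a free product of torsion free groups, suppose that $c$ is not conjugate into a factor, and that $c^j$, $j\geq1$, is a product of $e$ elements conjugate into factors. Then $j<e$ \cite{IK}.
\end{itemize}

For a compact 3-manifold $X$, let $\hat X$ be obtained by capping its boundary spheres with balls.

\begin{lemma}
Let $H_1,\dots,H_k\subset\pi_1W$ be finitely generated, freely indecomposable, and different from $1$ and $\Z$. There is a compact submanifold $X\subset W$, possibly disconnected, such that the components of $\partial X$ are $\pi_1$-injective in $W$, the components of $\hat X$ are irreducible, and each $H_i$ is conjugate into the group of a component of $X$.
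\end{lemma}
\begin{proof}
By (a) each $H_i$ is finitely presented. So there is a compact connected submanifold $X$ such that each inclusion $H_i\to\pi_1W$ factors through $\pi_1X$. If some component of $\partial X$ is not $\pi_1$-injective, the loop theorem gives a compressing disk for $\partial X$. If the disk lies outside $X$, add a neighborhood of it. If it lies inside, remove a neighborhood of it. By Kurosh's theorem each $H_i$ still factors, up to conjugacy, through the group of a component. The process stops, since each step simplifies $\partial X$. Finally cut $X$ along finitely many spheres so that the capped pieces are irreducible, and use Kurosh's theorem again.
\end{proof}

Each component of $X$ is $\pi_1$-injective in $W$. A closed component of $\hat X$ with nontrivial group is a closed summand of $W$.

\begin{lemma}
There is a universal constant $N_0$ with the following property. If $W$ has no closed summand, then $\pi_1W$ is torsion free. Moreover, for every finite set $S\subset\pi_1W$, either $H=\langle S\rangle$ is small, or two words of length at most $N_0$ in $S^{\pm1}$ generate a free group of rank two.
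\end{lemma}
\begin{proof}
By Grushko's theorem and Lemma 1, $H$ is a free product of copies of $\Z$ and of subgroups of groups $\pi_1\hat X$, where $\hat X$ is irreducible with nonempty incompressible boundary. So $H$ has cohomological dimension at most $2$, and it is torsion free. By (a) we may assume that $H$ is not virtually solvable.

If $H$ is a nontrivial free product, let it act on the corresponding tree. Otherwise $H$ embeds in the group of the double of some $\hat X$, and we let it act on the JSJ tree of the double. If $H$ fixes a vertex, it lies in the group of a hyperbolic or Seifert piece. Then its quotient by a cyclic normal subgroup embeds in $GL_3(\mathbb C)$, and (e) applies.

So assume that $H$ has no fixed point. By (d), no nontrivial element fixes a segment of length greater than $4$. By Serre's lemma some $h\in S\cup S^2$ is hyperbolic, with translation length $\ell\geq1$. As $H$ is not virtually cyclic, some $s\in S$ moves the axis of $h$. Put $h'=shs^{-1}$. The two axes overlap in length at most $\ell+4$, since otherwise one of $h^{-1}h'^{\pm1}$ would fix a segment of length greater than $4$. Hence $h^6$ and $h'^6$ generate a free group by ping-pong.
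\end{proof}

Below, a \emph{Seifert piece} in $W$ means a compact connected Seifert submanifold with nonabelian fundamental group, whose boundary is nonempty and $\pi_1$-injective in $W$.

\begin{lemma}
Suppose that $\pi_1W$ is torsion free.
\begin{enumerate}
\item Let $H_1,\dots,H_k\subset\pi_1W$ be finitely generated and nonabelian, and let $a_i\neq1$ be central in $H_i$. Suppose that no $H_i$ is conjugate into the group of a closed summand. Then there are Seifert pieces $Z_i$, any two equal or disjoint, such that $H_i$ is conjugate into $\pi_1Z_i$ and $a_i$ becomes a power of the fiber.
\item Let $Z$ be a Seifert piece. Suppose that $c\in\pi_1Z$ is not a power of the fiber, but some $c^j$ with $j\geq2$ is. Then the centralizer of $c$ in $\pi_1W$ is cyclic, generated by a conjugate of an exceptional fiber of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A group with nontrivial center is freely indecomposable. Apply Lemma 1, and then (c) in the components of $\hat X$ that carry the $H_i$. These components have nonempty boundary. We can push the Seifert submanifolds off a collar of this boundary, and isotope the capping balls into the collar. The Seifert submanifolds then lie in $W$.

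(2) The group of the base orbifold is a free product of cyclic groups, and the image $\bar c$ of $c$ is a nontrivial torsion element. The boundary curves of the base have infinite order, so $c$ is not conjugate in $\pi_1Z$ into a boundary torus. Thus $c$ fixes exactly one vertex of the Bass-Serre tree dual to $\partial Z\subset W$, and its centralizer lies in $\pi_1Z$. The centralizer of $\bar c$ is conjugate to the group of a cone point. The preimage of that group is generated by the exceptional fiber.
\end{proof}

\section{\bf{The case of a subgroup of the rationals}}

This section proves the following.

\begin{prop}
Let $(M^3,g,e^{-f}dv)$ be complete and orientable with $Ric_f\geq0$. If $\Gamma=\pi_1M$ is a subgroup of $\Q$, then it is cyclic.
\end{prop}

We assume throughout the section that $\Gamma$ is not cyclic, and we normalize so that $1\in\Gamma$. Then $\Gamma$ is dense in $\R$ and $\operatorname{Hom}(\Gamma,\Z)=0$. So every closed oriented surface in $M$ has zero intersection number with every loop, and it separates if it is embedded. Since $\Gamma$ is not a free product, every embedded sphere has a simply connected side.

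Fix a smooth knot $K$ representing $1\in\Gamma$. Let $N$ be a closed tubular neighborhood of $K$, with meridian $\mu$ and a longitude $k$. Put
$$E=M\setminus N,\qquad G=\pi_1E=\pi_1(M\setminus K).$$
The manifold $E$ has no closed summand, because the side of a sphere that contains $K$ is not simply connected.

Let $\omega:G\to\Gamma$ be the natural map. Its kernel is normally generated by $\mu$. The map $H_2(M)\to H_2(M,E)=\Z$ is intersection with $K$, so it vanishes, and $\mu$ has infinite order in $H_1(E)$. We can therefore fix a homomorphism
$$\lambda:G\to\Q,\qquad\lambda(\mu)=1,\quad\lambda(k)=0.$$

\subsection*{Cable spaces}

\begin{definition}
A cable space is a Seifert piece $Z\subset E$ whose regular fiber $F$ satisfies $\omega(F)\neq0$. Its slope is $\slope(Z)=\lambda(F)/\omega(F)$.
\end{definition}

\begin{lemma}
A cable space $Z$ is the region between two domains $V\subset V'$ which contain $N$, have torus boundary, and have fundamental group $\Z$. There are integers $n\geq1$ and $p\geq2$ such that
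$$\pi_1Z=\langle m,c\mid[m,c^p]=1\rangle,\qquad F=c^p,\qquad\omega(F)=1/n.$$
Here $m$ is the meridian of $V$ and $c$ is the only exceptional fiber. Put $w(Z)=np$. If $Z_1$ and $Z_2$ are disjoint cable spaces, then
\begin{equation}\label{slopes}
|\slope(Z_1)-\slope(Z_2)|\geq\min\{w(Z_1),w(Z_2)\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $T$ be a component of $\partial Z$. It separates $M$, and it compresses in $M$ because $\Gamma$ contains no $\Z^2$. Compression gives a sphere. The side of the sphere that contains $T$ is not simply connected, as $\omega(F)\neq0$, so the other side is. Hence $T$ bounds a domain $V(T)$ which is the connected sum of a solid torus and a simply connected manifold. It contains $N$, since $T$ is incompressible in $E$. Two domains of this kind with disjoint boundaries cannot cover $M$, for then $\Gamma$ would have two generators.

One component of $M\setminus\operatorname{int}Z$ contains $N$. Call it $V$. Since $\Gamma$ is not finitely generated, $Z$ has a boundary torus other than $\partial V$. By the previous remark it has only one, and this torus bounds $V'=V\cup Z$.

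As $\omega(m)=0$, the curve $m$ is not a fiber. So the fibration extends to the Dehn filling of $Z$ along $m$, whose group is $\pi_1V'=\Z$. The base of the filling is thus a disk with at most one cone point. Since $\pi_1Z$ is nonabelian, there is a cone point, of order $p\geq2$, and the core of the filling is a regular fiber. This gives the presentation. It also shows that $F$ generates $\pi_1V$ and $c$ generates $\pi_1V'$. We orient $F$ so that $K$ is homotopic to $F^n$ in $V$ with $n\geq1$. The meridians $m$ and $m'$ of $V$ and $V'$ then satisfy
\begin{equation}\label{mer}
\lambda(m)=\pm n,\qquad\lambda(m')=\pm np.
\end{equation}

Now let $Z_1$ and $Z_2$ be disjoint. Since $V_1'\cup V_2'\neq M$, we may assume $V_1'\subset V_2$. The kernel of $H_1(V_2\setminus\operatorname{int}V_1')\to H_1(V_2)$ is generated by $m_1'$. So some longitude $l$ on $\partial V_1'$ is homologous in $E$ to a positive multiple of $F_2$, and $\lambda(l)/\omega(l)=\slope(Z_2)$. On $\partial V_1'$ we have $F_1=p_1l+qm_1'$. Here $q\neq0$, because $F_1$ is a simple curve and $p_1\geq2$. By \eqref{mer},
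$$\slope(Z_1)=\slope(Z_2)\pm q\,n_1w(Z_1).\qedhere$$
\end{proof}

\begin{prop}
There is a constant $s_0$ such that $|\slope(Z)|\leq s_0$ for every cable space $Z$.
\end{prop}
\begin{proof}
Let $\omega_0$ be a closed 1-form on $M$ with periods $\omega$. Let $\lambda_0$ be a smooth 1-form on $M$ which is closed on $E$, with periods $\lambda$. Fix $\alpha_0$ such that $\alpha_0/2\pi$ is irrational and $e^{\pm i\alpha_0}$ are not eigenvalues of the Levi-Civita holonomy around $K$.

For $A=\alpha_0\omega_0$, there is no nonzero $\nabla^A$-parallel function or 1-form on $N$. By Rellich's theorem,
\begin{equation}\label{poincare}
\|u\|_{L^2(N)}\leq C\|\nabla^Au\|_{L^2(N)}
\end{equation}
for all functions and 1-forms $u$ on $N$. After doubling $C$, this persists for $A=\alpha_0\omega_0+\theta\lambda_0$ with $|\theta|$ small. It also holds, with the same constant, after adding $2\pi n\omega_0$ to $A$ for any integer $n$, since on $N$ this is a gauge transformation. All constants below are independent of $Z$.

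Suppose that $Z$ is a cable space with $|\slope(Z)|$ large. With $n,p$ as in Lemma 4, put
$$\theta=-\alpha_0/\slope(Z),\qquad\alpha=2\pi n+\alpha_0,\qquad A=\alpha\omega_0+\theta\lambda_0.$$
On $E$ the operator $d_A$ is flat. Up to complex conjugation, it computes cohomology with coefficients in the character $\chi=e^{i(\alpha\omega+\theta\lambda)}$. We have
$$\chi(c)=\exp\Big(i\,\frac{\alpha+\theta\slope(Z)}{np}\Big)=e^{2\pi i/p}.$$
So the maps $c:z\mapsto\chi(c)z$ and $m:z\mapsto\chi(m)z+1$ define an affine action of $\pi_1Z$ on $\mathbb C$ with no fixed point. This means that $H^1(Z;\chi)\neq0$. On the other hand, $\theta/2\pi$ is irrational, so by \eqref{mer} $\chi$ is nontrivial on both boundary tori. Hence $H^*(\partial Z;\chi)=0$. It follows that there is a $d_A$-closed 1-form $\xi_0$, compactly supported in $\operatorname{int}Z$, which is not $d_A$-exact on $Z$.

Let $\xi=\xi_0-\lim d_Au_j$ be the projection of $\xi_0$ onto the orthogonal complement of $d_AC_c^\infty(M)$. There is no nonzero parallel function on $N$, so an inequality like \eqref{poincare} holds for functions on each compact connected domain containing $N$. Thus $u_j$ converges in $W^{1,2}_{loc}$ to a function $u$. We have $\xi=\xi_0-d_Au$ and $d_A^*\xi=0$, so $u$ is smooth. Moreover,
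$$d_A\xi=-i\theta u\,d\lambda_0$$
is supported in $N$. On $N$ we have $\xi=-d_Au$, so \eqref{poincare} gives $\|d_A\xi\|\leq C|\theta|\,\|\xi\|_{L^2(N)}$. Now Proposition 1 and \eqref{poincare} give
$$\|\nabla^A\xi\|^2\leq C|\theta|\,\|\xi\|^2_{L^2(N)}\leq C'|\theta|\,\|\nabla^A\xi\|^2<\infty.$$
If $C'|\theta|<1$, then $\xi$ is parallel and vanishes on $N$. So $\xi=0$ and $\xi_0=d_Au$, a contradiction.
\end{proof}

\subsection*{The heat kernel}

Let $P_t(x,\cdot)$ be the heat kernel measure of $\Delta_f$ on the universal cover $\tilde M$. Since $Ric_f\geq0$, it is a probability measure \cite{BGL}. F.-Y. Wang's Harnack inequality \cite{W1} states that for every Borel set $U$,
\begin{equation}\label{harnack}
P_t(x,U)^2\leq e^{d(x,y)^2/2t}P_t(y,U).
\end{equation}
For probability measures we write $\|\nu-\nu'\|=\sup_U|\nu(U)-\nu'(U)|$.

For unbounded $f$, Busemann functions need not be $f$-subharmonic. However, infinite generation of $\Gamma$ provides a substitute.

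\begin{lemma}
There are a $\Gamma$-invariant 1-Lipschitz function $b$ on $\tilde M$, with $\Delta_fb\geq0$ weakly, and a ray $\sigma$ in $\tilde M$ with $b(\sigma(r))=r$.
\end{lemma}
\begin{proof}
Fix $o\in\tilde M$ and exhaust $\Gamma$ by increasing cyclic subgroups $\Gamma_i$. Put $O_i=(\Gamma\setminus\Gamma_i)o$ and $b_i=d(o,O_i)-d(\cdot,O_i)$. Then $b_i$ is $\Gamma_i$-invariant and $d(o,O_i)\to\infty$. Along a subsequence, $b_i$ converges to a $\Gamma$-invariant function $b$, and shortest segments from $o$ to $O_i$ converge to a ray $\sigma$ with $b(\sigma(r))=r$.

Let $y\in\Gamma o$, and let $x$ be a point outside the cut locus of $y$, at a large distance $\ell$. Along the segment from $y$ to $x$, put $h=\Delta d_y$ and $h_f=\Delta_fd_y=h-f'$. The Bochner formula gives $h_f'\leq-h^2/2$. At a fixed small distance $\rho$ from $y$ we have $h_f\leq C$ and $|f|\leq C$. By $\Gamma$-invariance, $C$ is independent of $y$. If $h_f(\ell)>0$, then $\int_\rho^\ell h^2\leq2C$. As $h_f$ is nonincreasing,
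$$(\ell-\rho)h_f(\ell)\leq\int_\rho^\ell(h-f')\leq\sqrt{2C\ell}+C+|f(x)|.$$
Distance functions are semiconcave away from their base points, so this upper bound for $\Delta_fd_y$ holds weakly. It follows that $\Delta_fb_i\geq-o(1)$ on compact sets.
\end{proof}

We regard $b$ also as a function on $M$ and on the universal cover $Y$ of $M\setminus K$. Let $d$ also denote the length metric of $Y$. The diffusion generated by $\Delta_f$, started in $M\setminus K$, almost surely never hits the curve $K$. So it lifts to a diffusion on $Y$, with $G$-equivariant transition probabilities $\hat P_t(x,\cdot)$.

The space $Y$ is incomplete, but $b$ keeps the diffusion $x_t$ away from $K$. Indeed, for $\beta>0$ we have $\Delta_fe^{-\beta b}\leq\beta^2e^{-\beta b}$, so $e^{-\beta b(x_t)-\beta^2t}$ is a supermartingale. Taking $\beta=\rho/2t$ gives
\begin{equation}\label{escape}
\Pr\Big(\min_{s\leq t}b(x_s)\leq b(x_0)-\rho\Big)\leq e^{-\rho^2/4t}\leq4t/\rho^2.
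\end{equation}

The second part of the next lemma is a local form of Bamler's variance estimate \cite{Ba}.

\begin{lemma}
Let $r>8\max_N|b|$, and let $x\in Y$ satisfy $b(x)\geq r/2$. With a universal constant $C$, the following hold for all $t,R>0$.
\begin{enumerate}
\item For every $y\in Y$,
$$\|\hat P_t(x,\cdot)-\hat P_t(y,\cdot)\|\leq C\Big(\frac{d(x,y)}{\sqrt t}+\frac{\sqrt t}r\Big).$$
\item If $x_t$ and $y_t$ are independent diffusions starting at $x$, then
$$\Pr\big(d(x_t,y_t)\geq R\sqrt t\big)\leq C\Big(\frac1{R^2}+\frac t{r^2}\Big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts we run a pair $(x_s,y_s)$ until the first time $T$ at which $b(x_s)=r/4$ or $d(x_s,y_s)=r/10$. Before time $T$, the ball of radius $r/8$ about $x_s$ avoids the preimage of $N$. So we may compute as on a complete manifold with $Ric_f\geq0$. By \eqref{escape}, the first stopping condition occurs before time $t$ with probability at most $64t/r^2$.

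(1) We may assume $d(x,y)\leq\sqrt t\leq r/20$. Use the Kendall-Cranston coupling by reflection \cite{Ke}\cite{Cr}; see \cite[\S2.3]{W2} for diffusions with drift. Until the two paths meet or $s=T$, it satisfies
$$d(x_s,y_s)\leq d(x,y)+2\sqrt2B_s,$$
where $B$ is a standard Brownian motion. The right side stays positive up to time $t$ with probability at most $Cd(x,y)/\sqrt t$. It reaches $r/10$ before $0$ with probability at most $10d(x,y)/r$. Outside these three events the paths have met by time $t$, which proves (1).

(2) Consider a minimizing geodesic of length $\ell>0$ from $z$ to $z'$, with parallel orthonormal normal fields $e_1,e_2$. Apply the second variation formula to the four fields $\cos(\pi s/2\ell)e_i$ and $\sin(\pi s/2\ell)e_i$, and add the results. The drift terms at the two endpoints contribute $f'(0)-f'(\ell)=-\int f''$. In the barrier sense we get
$$(\Delta_f^z+\Delta_f^{z'})d\leq\frac{\pi^2}{2\ell}-\int_0^\ell Ric_f(\partial_s,\partial_s)\,ds\leq\frac{\pi^2}{2\ell}.$$
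So $(\Delta_f^z+\Delta_f^{z'})d^2\leq\pi^2+4<14$, and this also holds on the diagonal. Hence $\mathbb E\,d^2(x_{t\wedge T},y_{t\wedge T})\leq14t$. Chebyshev's inequality at the levels $R\sqrt t$ and $r/10$ gives (2).
\end{proof}

Consider the graph whose vertices are the elements $a\in G$ with $\omega(a)\neq0$, where two vertices are joined if they commute.

\begin{prop}
This graph has a connected component $\mathcal C$ with $\inf_{\mathcal C}|\omega|=0$.
\end{prop}
\begin{proof}
Let $\Pi:Y\to\tilde M$ be the natural map, which is equivariant with respect to $\omega$. Lift a tail of $\sigma$ to a path $\hat\sigma$ in $Y$. Fix $\delta=1/(2N_0)$, with $N_0$ as in Lemma 2. For a small $\epsilon>0$ and large $r$, put
$$\tau=\epsilon^4r^2,\qquad t=\epsilon^2r^2,\qquad\nu_r=\hat P_{\tau+t}(\hat\sigma(r),\cdot),$$
$$\mathcal A_r=\{a\in G:\ \omega(a)\neq0,\ \|a\nu_r-\nu_r\|<\delta\}.$$

We claim that $\epsilon$ and an integer $J$ can be chosen with the following property. For every $\gamma\in\Gamma\setminus\{0\}$ and all $r\geq r(\gamma)$, the set $\mathcal A_r$ contains an element $a$ with $\omega(a)\in\{\gamma,2\gamma,\dots,J\gamma\}$.

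Let $x_s$ and $y_s$ be independent diffusions starting at $\hat\sigma(r)$. Apply \eqref{escape} and Lemma 6(2) with $R=\epsilon^{-1/3}$. Outside an event of probability $C\epsilon^{2/3}$, we have $b(x_\tau)\geq r/2$ and $d(x_\tau,y_\tau)\leq\epsilon^{2/3}\sqrt t$. Since $\nu_r=\mathbb E\hat P_t(y_\tau,\cdot)$, Lemma 6(1) gives
$$\mathbb E\|\hat P_t(x_\tau,\cdot)-\nu_r\|\leq\mathbb E\|\hat P_t(x_\tau,\cdot)-\hat P_t(y_\tau,\cdot)\|\leq C\epsilon^{2/3}.$$
Fix $\epsilon$ so that the right side is at most $\delta/4$. Then the open set
$$U=\{y\in Y:\|\hat P_t(y,\cdot)-\nu_r\|<\delta/2\}$$
contains $x_\tau$ with probability at least $1/2$. Hence $P_\tau(\sigma(r),\Pi U)\geq1/2$.

Fix an integer $J\geq4e^{2/\epsilon^4}$. For $r$ large, the translates of $\sigma(r)$ by $0,\gamma,\dots,J\gamma$ lie within distance $2r$ of $\sigma(0)$. By \eqref{harnack}, each of the corresponding translates of $\Pi U$ has $P_\tau(\sigma(0),\cdot)$-measure at least $\frac14e^{-2/\epsilon^4}$. So two of them intersect. Thus there are $y\in U$ and $a\in G$ with $ay\in U$ and $\omega(a)\in\{\gamma,\dots,J\gamma\}$. Then
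$$\|a\nu_r-\nu_r\|\leq\|a\nu_r-a\hat P_t(y,\cdot)\|+\|\hat P_t(ay,\cdot)-\nu_r\|<\delta,$$
and the claim follows.

Next we show that the squares of any two elements of $\mathcal A_r$ commute. Otherwise Lemma 2 gives free generators $u,v$ of a free subgroup, each of which moves $\nu_r$ by less than $1/2$. Using a Borel fundamental domain, push $\nu_r$ forward to a probability measure $\nu$ on $\langle u,v\rangle$. Let $B(s)$ be the set of reduced words beginning with the letter $s$. Since $B(u)\cup uB(u^{-1})$ is the whole group, $\nu(B(u))+\nu(B(u^{-1}))>1/2$. The same holds for $v$. The four sets are disjoint, so this is impossible.

By the claim, $\mathcal A_r$ is nonempty for all $r\geq r(1)$. So for each such $r$, the squares of its elements determine a component of the graph. The measure $\nu_r$ is continuous in $r$, so each $a$ lies in $\mathcal A_r$ for an open set of $r$. The component is therefore independent of $r$. Call it $\mathcal C$. The claim gives $\inf_{\mathcal C}|\omega|\leq2J|\gamma|$ for every nonzero $\gamma\in\Gamma$, and $\Gamma$ is dense in $\R$.
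\end{proof}

\subsection*{Proof of Proposition 2}

Let $\mathcal C$ be given by Proposition 4. We derive a contradiction in each of two cases.

\medskip
\emph{Case 1: some element of $\mathcal C$ has nonabelian centralizer in $G$.}

Let $a\in\mathcal C$, and take a shortest path in $\mathcal C$ from $a$ to an element $a'$ with nonabelian centralizer. An interior vertex of the path would have abelian centralizer, so it could be skipped. Thus $a$ commutes with $a'$, and it lies in a finitely generated nonabelian group in which $a'$ is central. By Lemma 3(1), $a$ is conjugate into the group of a cable space $Z$. So $|\omega(a)|\geq1/w(Z)$. By Proposition 4, the numbers $w(Z)$ are unbounded.

Choose cable spaces $Z_1,Z_2$ with $2s_0<w(Z_1)<w(Z_2)$. They may intersect. Applying Lemma 3(1) to their groups, we get cable spaces $Z_1^*,Z_2^*$, equal or disjoint, with $\pi_1Z_i$ conjugate into $\pi_1Z_i^*$. The exceptional fiber $c_i$ of $Z_i$ is not central in $\pi_1Z_i$. So it is not a power of the fiber of $Z_i^*$, although $c_i^{p_i}$ is. By Lemma 3(2), the centralizer of $c_i$ in $G$ is generated by $c_i$, and also by a conjugate of the exceptional fiber of $Z_i^*$. Hence $w(Z_i^*)=w(Z_i)$.

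In particular $Z_1^*$ and $Z_2^*$ are different, so they are disjoint. By \eqref{slopes} their slopes differ by more than $2s_0$. This contradicts Proposition 3.

\medskip
\emph{Case 2: every element of $\mathcal C$ has abelian centralizer.}

Then commutation is transitive on $\mathcal C$, so $\mathcal C$ generates an abelian group $\Lambda$. The group $\omega(\Lambda)$ is not cyclic, so $\Lambda$ embeds in $\Q$ by (b). Fix $a\in\Lambda\setminus\{1\}$ with $\omega(a)\in\Z$. For arbitrarily large $j$ there is $c\in\Lambda$ with $c^j=a$.

Suppose first that $a$ lies in a finitely generated, noncyclic, freely indecomposable subgroup of $G$. By Lemma 1, after conjugation $a\in\pi_1X$, where $X\subset E$ is compact and connected with $\pi_1$-injective boundary. Consider the Bass-Serre tree dual to $\partial X$. Every edge has an endpoint corresponding to $X$. Choose a root $c\in\Lambda$ of $a$ such that $\omega(c)$ is not in the cyclic group $\omega(\pi_1X)$. Then $c$ is elliptic, and it fixes no vertex corresponding to $X$. So it fixes exactly one vertex, which is then fixed by $\Lambda$. The element $a$ fixes an edge at this vertex. Thus, after conjugation,
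$$\Lambda\subset\pi_1W,\qquad a\in\pi_1\Sigma,\qquad c\notin\pi_1\Sigma,$$
where $W$ is a component of $E\setminus\operatorname{int}X$ and $\Sigma$ is a component of $\partial W$.

Let $D$ be the interior of the double of $W$ along $\Sigma$. Its group $\pi_1W*_{\pi_1\Sigma}\pi_1W$ is torsion free, and $\omega$ extends to it by folding. The element $c$ and its mirror image $c'$ generate a nonabelian group $H$ in which $a$ is central. The group $H$ is not conjugate into the group of a closed summand of $D$. Indeed, such a free factor would contain the centralizer of $c$, and hence $\Lambda$, while its image under $\omega$ is cyclic. By Lemma 3(1), $H$ lies in the group of a Seifert piece of $D$, with $a$ a power of the fiber. If $c$ were a power of the fiber, then $c'$ would either commute with it or invert it. The first is false, and so is the second, since $c'$ commutes with $a$. By Lemma 3(2), the centralizer of $c$ is cyclic. But it contains $\Lambda$, a contradiction.

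Suppose finally that $a$ lies in no such subgroup. Write
$$a=k^{\omega(a)}\prod_{i=1}^eg_i\mu^{\pm1}g_i^{-1},$$
and choose $c\in\Lambda$ with $c^j=a$ and $j>e$. By Grushko's theorem, $H=\langle c,\mu,k,g_1,\dots,g_e\rangle$ is a free product of copies of $\Z$ and of noncyclic freely indecomposable groups. The subgroup $\langle\mu,k\rangle\cong\Z^2$ is conjugate into a noncyclic factor. So $a$, and hence $c$, is trivial in the free group obtained by killing the noncyclic factors. Thus $c$ is not conjugate into a factor $\Z$. By assumption it is not conjugate into a noncyclic factor either. Now (f) gives $j<e+1$, a contradiction. \qed

\section{\bf{Application to the fundamental group of complete 3-manifolds}}

By \cite{L1}, the fundamental group of a complete 3-manifold with $Ric\geq0$ is also the group of a complete 3-manifold with nonnegative sectional curvature. The proof there rests on a splitting of the universal cover. Section 4 shows that no such splitting holds for general $f$. The conclusion about the group nevertheless remains true.

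\begin{theorem}
Let $(M^3,g,e^{-f}dv)$ be complete and connected with $Ric_f\geq0$, where $f$ is any smooth function.
\begin{itemize}
\item The group $\pi_1M$ is finitely generated and virtually abelian.
\item If $M$ is noncompact and orientable, then $\pi_1M$ is finite, $\Z$, $\Z^2$ or the Klein bottle group. If also $\pi_2M=0$, then $M$ is homotopy equivalent to a point, a circle, a torus or a Klein bottle.
\end{itemize}
In the orientable case, the groups that occur are exactly the fundamental groups of complete orientable 3-manifolds with nonnegative sectional curvature.
\end{theorem}
\begin{proof}
Passing to a double cover, we may assume that $M$ is orientable. Let $\Gamma=\pi_1M$. On $\tilde M$ we have the gradient estimate $|\nabla P_t\varphi|\leq\sup|\varphi|/\sqrt{2t}$; see \cite{BGL}. Hence $\|\gamma P_t(x,\cdot)-P_t(x,\cdot)\|\to0$ as $t\to\infty$, for each $\gamma\in\Gamma$. The argument with reduced words in Proposition 4 shows that $\Gamma$ has no nonabelian free subgroup.

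Suppose that $M$ has no closed summand. By Lemma 2, every finitely generated subgroup of $\Gamma$ is small. So the squares generate an abelian subgroup $\Gamma'$. It has index at most $4$, because small groups have at most two generators. If $\Gamma'$ were not finitely generated, it would be a noncyclic subgroup of $\Q$ by (b). The corresponding cover of $M$ would then contradict Proposition 2. Thus $\Gamma$ is finitely generated, and so it is small.

Now suppose that $M=Q\#M'$ with $Q$ closed and $\pi_1Q\neq1$. Since $\Gamma=\pi_1Q*\pi_1M'$ has no nonabelian free subgroup, either $M'$ is simply connected or both factors have order two. In the second case $M'$ has a closed summand by Lemma 2, and we absorb it into $Q$. So we may assume that $M'$ is simply connected and $\Gamma=\pi_1Q$.

If $\Gamma$ is finite, there is nothing more to prove for the first item. If $\Gamma$ is infinite, geometrization shows that $Q$ is finitely covered by $\mathbb S^2\times\mathbb S^1$ or by a torus bundle \cite{AFW}. So a finite cover of $M$ contains a closed orientable nonseparating surface. By Corollary 1, this cover has a nonzero parallel 1-form. Thus $\tilde M$ is isometric to a product $\Sigma\times\R$, and it has at most two ends. If $M'$ were noncompact, $\tilde M$ would have infinitely many ends. Hence $M$ is closed, $f$ is bounded, and $\Gamma$ is virtually abelian by \cite[\S6]{WW}.

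This proves the first item and the list in the second. If $M$ is noncompact and $\pi_2M=0$, then $M$ is aspherical. So $\Gamma$ is torsion free, and it determines the homotopy type of $M$.

Finally, each small group is the group of a complete orientable flat 3-manifold. In the remaining cases $\Gamma=\pi_1Q$ is virtually abelian, so by geometrization $Q$ is modeled on $\mathbb S^3$, $\mathbb S^2\times\R$ or $\R^3$. For the converse, take $f=0$.
\end{proof}

Theorem 2 also restricts the form of counterexamples to Milnor's original conjecture.

\begin{cor}
Let $X$ be a complete connected manifold of any dimension with $Ric\geq0$. Suppose that $X$ is a warped product with closed fiber over a 3-manifold, or that a compact Lie group acts freely and isometrically on $X$ with 3-dimensional quotient. Then $\pi_1X$ is finitely generated.
\end{cor}
\begin{proof}
In both cases $X$ has a Riemannian submersion to a complete 3-manifold $M$, with closed fibers, and horizontal transport preserves the volume of the fibers up to a constant factor. By a theorem of Lott \cite{Lo}, $M$ has $Ric_f\geq0$, where $e^{-f}$ is the volume of the fiber. Now apply Theorem 2 and the homotopy sequence of the fibration.
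\end{proof}

\begin{remark}
By \cite{BNS1}\cite{BNS2}\cite{WY}, finite generation fails in every dimension above three, even for constant $f$. Theorem 2 does not determine the diffeomorphism type of $M$. In particular, although Theorem 1 excludes the Whitehead manifold, we have not shown that every contractible complete 3-manifold with $Ric_f\geq0$ is diffeomorphic to $\R^3$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.
\bibitem{BE} D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives}, Lecture Notes in Math. 1123, Springer, 1985.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{Ba} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{Br} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.
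\bibitem{BNS1} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).
\bibitem{BNS2} E. Bru\`e, A. Naber and D. Semola, \emph{Six dimensional counterexample to the Milnor conjecture}, arXiv:2311.12155.
\bibitem{Ca} G. Carron, \emph{Open 3-manifolds with non negative Ricci curvature in a spectral or integral sense}, arXiv:2603.01887.
\bibitem{Cr} M. Cranston, \emph{Gradient estimates on manifolds using coupling}, J. Funct. Anal. 99 (1991).
\bibitem{CMS} A. Cucinotta, M. Magnabosco and D. Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.
\bibitem{EM} B. Evans and L. Moser, \emph{Solvable fundamental groups of compact 3-manifolds}, Trans. Amer. Math. Soc. 168 (1972).
\bibitem{FS} Y. Fujitani and Y. Sakurai, \emph{Stability of weighted minimal hypersurfaces under a lower 1-weighted Ricci curvature bound}, arXiv:2508.20405.
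\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem{He} J. Hempel, \emph{Residual finiteness for 3-manifolds}, Ann. of Math. Stud. 111, Princeton, 1987.
\bibitem{IK} S. V. Ivanov and A. A. Klyachko, \emph{Quasiperiodic and mixed commutator factorizations in free products of groups}, Bull. London Math. Soc. 50 (2018).
\bibitem{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. no. 220 (1979).
\bibitem{Ke} W. Kendall, \emph{Nonnegative Ricci curvature and the Brownian coupling property}, Stochastics 19 (1986).
\bibitem{Lc} A. Lichnerowicz, \emph{Vari\'et\'es riemanniennes \`a tenseur C non n\'egatif}, C. R. Acad. Sci. Paris 271 (1970).
\bibitem{L1} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).
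\bibitem{L2} G. Liu, \emph{Stable weighted minimal surfaces in manifolds with nonnegative Bakry-Emery Ricci tensor}, arXiv:1211.3770.
\bibitem{Lo} J. Lott, \emph{Some geometric properties of the Bakry-\'Emery-Ricci tensor}, Comment. Math. Helv. 78 (2003).
\bibitem{Mi} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).
\bibitem{Pa} J. Pan, \emph{A proof of Milnor conjecture in dimension 3}, arXiv:1703.08143.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Ann. of Math. Stud. 102, Princeton, 1982.
\bibitem{Sc} G. P. Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. 7 (1973).
\bibitem{W1} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997).
\bibitem{W2} F.-Y. Wang, \emph{Analysis for diffusion processes on Riemannian manifolds}, World Scientific, 2014.
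\bibitem{WW} G. Wei and W. Wylie, \emph{Comparison geometry for the Bakry-Emery Ricci tensor}, J. Differential Geom. 83 (2009).
\bibitem{WZ} H. Wilton and P. Zalesskii, \emph{Profinite properties of graph manifolds}, Geom. Dedicata 147 (2010).
\bibitem{WY} N. Wu and Z. Yan, \emph{Pr\"ufer 2-group and Milnor's conjecture on fundamental groups}, arXiv:2608.15505.
\bibitem{YZ} J. You and H. Zhang, \emph{On the classification of 3-manifolds admitting positive scalar curvature}, arXiv:2612.20634.
\end{thebibliography}

\end{document}
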